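\documentclass{amsart}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\rp}{\mathbb{R}}
\newcommand{\cp}{\mathbb{C}}
\newcommand{\qp}{\mathbb{Q}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\zp}{\mathbb{Z}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}

\newtheorem{lemm}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\newtheorem{rema}{Remark}

\title{A sharp inequality for the defect of nodal threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the defect of a nodal hypersurface of degree $d$ in $\pp^4$ is less than $11(d-1)^2$. This order of growth is optimal, while the classical Hodge-theoretic bound is cubic in $d$. The result comes from a sharp inequality between the degree, the defect and the number of nodes, obtained from the Hodge--Riemann relations on the fibre square of a general projection to the plane. The inequality holds for double solids as well. It implies that a nodal quintic threefold has at most $132$ nodes and that a nodal octic surface has at most $172$ nodes.
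\end{abstract}

\maketitle

\section{Introduction and main results}

This article deals with the size of the divisor class group of a nodal complex threefold. A variety is called nodal if its only singularities are ordinary double points. The Picard group of a nodal hypersurface $X\subset\pp^4$ has rank one, but $X$ may carry many Weil divisors that are not Cartier. They are counted by the \emph{defect}
$$
r:=\rank \Cl(X)-1.
$$
This number measures the failure of factoriality and of Poincar\'e duality, and together with the degree and the number of nodes it determines the Hodge numbers of the blow-up of $X$ at its nodes. The largest possible defect is known for cubics and for quartics. In arbitrary degree $d$, restriction to a hyperplane section gives an upper bound asymptotic to $2d^3/3$, whereas the standard examples have defect of order $d^2$. We show that the examples give the true order of growth.

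\vskip2mm
\noindent
{\bf Main results.} Throughout, $X$ is a threefold of one of the following two types:
\begin{itemize}
\item[$(A)$] a nodal hypersurface of degree $d\ge 3$ in $\pp^4$;
\item[$(B)$] a double cover of $\pp^3$ branched along a nodal surface of even degree $d\ge 4$.
\end{itemize}
We write $r$ for its defect and $N$ for its number of nodes. In case $(B)$, $N$ is also the number of nodes of the branch surface.

\begin{theo}
In case $(A)$ we have $r<11(d-1)^2$, and the value $r=(d-1)^2$ occurs in every degree. In case $(B)$ we have $r<8(d-1)$, and the value $r=d-1$ occurs in every even degree.
\end{theo}

The reason behind these bounds is that a large defect requires many nodes. To state this precisely, we set
$$
\gamma:=(d-1)^2 \quad\text{in case $(A)$},\qquad \gamma:=d-1\quad\text{in case $(B)$}.
$$

\begin{theo}
If $r\ge 1$, then
$$
\frac{d^2}{2N}\le \frac{1}{r}+\frac{1}{\gamma}.
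$$
\end{theo}

Equality is attained in every degree. It also holds for the Segre cubic, for the Burkhardt quartic, and for the double solids branched along a Kummer quartic or along Barth's sextic (see Subsection $3.2$).

Here is the idea of the proof. On a small resolution, a divisor class $D$ has a degree $q_p(D)$ on the curve lying over the node $p$. The sum of the squares of these degrees is given by a self-intersection formula. To control their fourth powers, we project $X$ onto $\pp^2$ and form the fibre square of the resulting family of curves. Each node gives a surface of self-intersection $2$ in this fourfold, and each pair of divisors gives a cycle of codimension two. The Hodge--Riemann relations bound the intersection numbers of these cycles, and the Cauchy--Schwarz inequality then gives Theorem $2$.

Conversely, it is classical that many nodes force a large defect. Playing the two facts against each other, we obtain bounds for the number of nodes itself.

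\begin{theo}
A nodal quintic in $\pp^4$ has defect at most $31$ and at most $132$ nodes. A nodal sextic in $\pp^4$ has at most $310$ nodes. A nodal octic surface in $\pp^3$ has at most $172$ nodes.
\end{theo}

To our knowledge, the best earlier bounds for these numbers of nodes were $135$ and $320$, due to Varchenko \cite{Var}, and $174$, due to Miyaoka \cite{Miy}.

\vskip3mm
\noindent
{\bf Related results.} The defect was studied by Clemens \cite{Cle} for double solids and by Werner \cite{Wer} for hypersurfaces. It equals the superabundance of a linear system passing through the nodes; see also \cite{Dim} and \cite{Cyn}.

\vskip1mm
\noindent {\it Bounds involving the defect.} The maximal defect is $5$ for nodal cubics \cite{FW} and $15$ for nodal quartics, the latter bound holding for all terminal quartics by work of Kaloghiros \cite{Kal}. These results rely on the geometry of Fano threefolds. We know of no earlier bound of order less than $d^3$ in general. In the other direction, Cheltsov \cite{Ch1}, \cite{Ch2} determined the least number of nodes needed for the defect to be positive.

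\vskip1mm
\noindent {\it Bounds for the number of nodes.} Van Straten \cite{vS} found a quintic threefold with $130$ nodes, and Endra{\ss} \cite{End} an octic surface with $168$ nodes. For sextic surfaces the maximum is $65$, by Barth \cite{Bar} and Jaffe--Ruberman \cite{JR}.

\vskip1mm
\noindent {\it Methods.} Comparing quadratic and quartic sums of charges in order to bound a rank is an idea of Park and Taylor \cite{PT}, who applied it to the anomaly equations of six-dimensional supergravity. Index theorems on the fibre square of a family of curves play a central role in Zhang's work \cite{Zha}. Our Lemma $2$ is an elementary variant of the Hodge--Riemann relations of de Cataldo and Migliorini \cite{dCM}.

\vskip3mm
\noindent
{\bf Organization.} Theorem $2$ is proved in Section $2$. Theorems $1$ and $3$ are deduced from it in Section $3$, which also describes cases of equality. Section $4$ compares our bounds with earlier ones and discusses their limits. Section $5$ is a short conclusion.

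\section{Proof of Theorem $2$}

Subsection $2.1$ contains the formula for the sum of squares and a positivity lemma for singular fourfolds. We construct the fibre square in Subsection $2.2$ and apply the lemma to it in Subsection $2.3$. Pull-backs of divisor classes by birational morphisms are denoted by the same letter as the classes themselves.

\subsection{Notations and preliminary lemmas}

We treat both cases together by viewing $X$ as a hypersurface of degree $d$ in $\pp:=\pp(1,1,1,1,a)$, where $a=1$ in case $(A)$ and $a=d/2$ in case $(B)$. It lies in the smooth locus of $\pp$. Let $H$ be the class of $\mathcal{O}_X(1)$ and let $n:=d/a$. Then
$$
H^3=n,\qquad K_X=(d-4-a)H,\qquad \gamma=(d-1)(n-1).
$$
We have $H^1(\mathcal{O}_X)=H^2(\mathcal{O}_X)=0$, and $\Pic(X)_\rp=\rp H$ by the Lefschetz theorem.

Let $X'\to X$ be a small projective morphism with $X'$ $\qp$-factorial \cite{Kaw}. Over a node $p$, it is either an isomorphism or one of the two small resolutions. In the second case we say that $p$ is \emph{resolved}, and we denote by $C_p\simeq\pp^1$ the exceptional curve. We identify $\Cl(X)_\rp$ with $\Pic(X')_\rp$. For $D$ in this space, we put $q_p(D):=D\cdot C_p$ if $p$ is resolved and $q_p(D):=0$ otherwise. Up to sign, $q_p(D)$ is the image of $D$ in the analytic class group of the node. So the common kernel of the $q_p$ is $\Pic(X)_\rp=\rp H$. The space
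$$
W:=\{D\in \Pic(X')_\rp;\ DH^2=0\}
$$
has dimension $r$, and we endow it with the form $\langle D,D'\rangle:=-DD'H$.

\begin{lemm}
For all $D\in W$ we have
$$
\sum_p q_p(D)^2=d\,\langle D,D\rangle .
$$
In particular, the form $\langle\cdot,\cdot\rangle$ is positive definite on $W$.
\end{lemm}

\begin{proof}
Let $\widehat{\pp}$ be the blow-up of $\pp$ at the nodes, with exceptional divisors $P_p$, and let $i:\widehat{X}\to\widehat{\pp}$ be the strict transform of $X$. It is smooth and dominates $X'$. Its normal bundle has class $dH-2\sum Q_p$, where $Q_p:=P_p\cap\widehat{X}\simeq\pp^1\times\pp^1$. If $l,l'$ are the two rulings of $Q_p$, suitably ordered, then $D$ restricts to $q_p(D)\,l$ and $Q_p$ restricts to $-l-l'$. Hence
$$
\widehat{D}:=D+\frac12\sum_p q_p(D)Q_p
$$
restricts to $\frac12 q_p(D)(l-l')$ on $Q_p$. This gives
$$
\widehat{D}H^2=0,\qquad \widehat{D}Q_p^2=0,\qquad \widehat{D}^2Q_p=-\tfrac12 q_p(D)^2,\qquad \widehat{D}^2H=-\langle D,D\rangle.
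$$
The variety $\widehat{\pp}$ satisfies Poincar\'e duality over $\rp$, and $H^4(\widehat{\pp},\rp)$ is spanned by $H^2$ and the $P_p^2$. The first two equalities therefore show that $i_*\widehat{D}=0$. It follows that
$$
0=\widehat{D}\cdot i^*i_*\widehat{D}=\widehat{D}^2\Big(dH-2\sum_p Q_p\Big)=-d\,\langle D,D\rangle+\sum_p q_p(D)^2 .
$$
The last assertion holds because $W\cap\rp H=0$.
\end{proof}

We use the Hodge--Riemann relations in the following form \cite{Voi}. If $T$ is a smooth projective fourfold with Picard number $\rho(T)$, then the intersection form on the real span of the rational Hodge classes of $H^4(T)$ has exactly $\rho(T)-1$ negative eigenvalues. Indeed, given an ample class $L$, the form is positive on the primitive classes and on $L^2$, and negative on the products of $L$ with primitive divisor classes.

We need a version for singular varieties. Let $Z$ be an integral projective fourfold and let $T\to Z$ be a projective resolution which is an isomorphism over the smooth locus of $Z$. A prime divisor of $T$ is \emph{exceptional} if its image in $Z$ has dimension at most $2$. A class in $H^4(T,\rp)$ is \emph{admissible} if it is a real linear combination of products of two Cartier classes of $Z$ and of classes of projective surfaces contained in the smooth locus of $Z$.

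\begin{lemm}
Let $\mathcal{N}$ be a finite dimensional space of $\rp$-Cartier classes on $Z$, let $A$ be a nef class on $Z$ and let $\theta$ be admissible. Suppose that
\begin{enumerate}
\item[(i)] $\NS(T)_\rp$ is spanned by $\mathcal{N}$ and the exceptional divisors;
\item[(ii)] the form $(x,y)\mapsto xyA^2$ has signature $(1,\dim\mathcal{N}-1)$ on $\mathcal{N}$;
\item[(iii)] $\theta Ax=0$ for all $x\in\mathcal{N}$.
\end{enumerate}
Then $\theta^2\ge 0$.
\end{lemm}

\begin{proof}
Let $A_k$ be rational ample classes on $Z$ tending to $A$. For $k$ large, (ii) holds for $A_k$, so there is a unique $x_k\in\mathcal{N}$ such that $(\theta-A_kx_k)A_ky=0$ for all $y\in\mathcal{N}$. By (iii), $x_k$ tends to $0$. Since $\theta-A_kx_k$ is admissible, it is enough to treat the case where $A$ is rational and ample.

Fix an ample divisor $L$ on $T$. For $i=0,1,2$, let $\mathcal{E}_i$ be the real vector space with basis the exceptional divisors whose image has dimension $i$. The product of an element of $\mathcal{E}_i$ with $i+1$ Cartier classes of $Z$ is zero.

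The form $(\xi,\xi')\mapsto\xi\xi'A^iL^{2-i}$ is negative definite on $\mathcal{E}_i$. To see this, cut $T$ by $i$ general members of a large multiple of $A$ and by $2-i$ general members of a large multiple of $L$. We get a smooth surface mapping birationally onto its image in $Z$. The basis elements of $\mathcal{E}_i$ cut out on it nonzero contracted curves with no common component, and we apply Mumford's theorem \cite{Mum} that the intersection matrix of contracted curves is negative definite.

For $\epsilon>0$, consider the classes
$$
Ax+A\xi_2+\epsilon^{-1/2}(A+\epsilon L)\xi_1+L\xi_0,\qquad x\in\mathcal{N},\ \xi_i\in\mathcal{E}_i.
$$
They are orthogonal to $\theta$, by (iii) and by admissibility. As $\epsilon$ tends to $0$, the square of such a class tends to
$$
x^2A^2+\xi_2^2A^2+2\xi_1^2AL+\xi_0^2L^2 .
$$
So for $\epsilon$ small, these classes contain a negative definite subspace of dimension $\dim\mathcal{N}-1+\sum\dim\mathcal{E}_i$. By (i), this dimension is at least $\rho(T)-1$. If we had $\theta^2<0$, we would get a negative definite subspace of dimension $\rho(T)$, against the Hodge--Riemann relations.
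\end{proof}

\subsection{The fibre square of a general projection}

Choose three general sections of $\mathcal{O}_X(1)$. They vanish simultaneously, and transversally, at $n$ smooth points of $X$. Let $Y\to X'$ be the blow-up of these points, with exceptional divisors $B_1,\ldots,B_n$. The sections define a morphism
$$
f:Y\to\pp^2,
$$
and the pull-back of a line has class $h:=H-\sum B_j$. All fibres of $f$ are curves and $Y$ is Cohen--Macaulay, so $f$ is flat. We have
\begin{equation}\label{Y}
Hh=H^2,\qquad H^3=n,\qquad h^3=0 .
\end{equation}
The relative canonical class is $\omega:=K_Y+3h=(d-2-a)H+h$, whence
\begin{equation}\label{omega}
\omega H^2=(d-1-a)n=\gamma-1 .
\end{equation}
Let $W'$ be the space of classes $\sum c_jB_j$ with $\sum c_j=0$, and let $V:=W\oplus W'$. The threefold $Y$ is $\qp$-factorial, and
\begin{equation}\label{V}
\Pic(Y)_\rp=\rp H\oplus\rp h\oplus V,\qquad DH^2=DHh=Dh^2=0\quad\text{for } D\in V.
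\end{equation}

We will need $f$ in local coordinates. The projection being general, the fibre through a node $p$ of $X$ has an ordinary double point at $p$. By the Morse lemma with parameters, $X$ has a local equation $xy=\psi(s,t)$, where $(s,t)$ are coordinates on $\pp^2$. As $p$ is a node, $\psi$ has a nondegenerate critical point, so we may suppose that $\psi=st$. Assume that $p$ is resolved. Up to exchanging $x$ and $y$, a neighbourhood of $C_p$ in $Y$ is then a neighbourhood of the zero section in $\mathcal{O}_{\pp^1}(-1)^{\oplus 2}$, with
\begin{equation}\label{loc}
x=u\lambda_0,\qquad y=v\lambda_1,\qquad s=u\lambda_1,\qquad t=v\lambda_0 .
\end{equation}
Here $(\lambda_0:\lambda_1)$ are coordinates on $\pp^1$ and $(u,v)$ are the fibre coordinates.

\begin{lemm}
All but finitely many fibres of $f$ are integral curves. The Jacobian $J$ of the generic fibre of $f$ satisfies $\End_{\cp(\pp^2)}(J)=\zp$.
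\end{lemm}

\begin{proof}
The fibres over a general line of $\pp^2$ form a general pencil on a general surface $S\in|H|$. In case $(A)$, this is a Lefschetz pencil of plane curves of degree $d\ge3$. In case $(B)$, it consists of the double covers of a general pencil of lines, branched at their intersections with a smooth plane curve of degree $d\ge4$. In both cases, every member has at worst a single node and is therefore integral. So the constructible set of points of $\pp^2$ with a nonintegral fibre misses a general line, and it is finite.

We now use Picard--Lefschetz theory \cite{Voi}. The vanishing cycles of the pencil span the first rational cohomology group of a smooth member, because $H^1(S,\qp)=0$. They are conjugate up to sign under monodromy, because the discriminant is irreducible: it is the dual of $S$ in case $(A)$ and the dual of the branch curve in case $(B)$. An endomorphism of $J$ acts on this cohomology group and commutes with monodromy. Commuting with the transvection along a vanishing cycle, it has this cycle as an eigenvector, and conjugate cycles have the same eigenvalue. Hence it is a scalar.
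\end{proof}

Let $Z_0:=Y\times_{\pp^2}Y$, with projection $\pi:Z_0\to\pp^2$. It is flat over $\pp^2$ with geometrically integral generic fibre, so it is an integral fourfold. Let
$$
Z\to Z_0
$$
be the blow-up of the diagonal, and let $E$ be the Cartier divisor of $Z$ obtained as the inverse image of the diagonal. For a class $\alpha$ on $Y$, we denote by $\alpha_1$ and $\alpha_2$ its pull-backs to $Z$ by the two projections. We have $h_1=h_2$, and we simply write $h$ for this class. We fix a resolution $T\to Z$ as in Lemma $2$.

Let $R\subset Y$ be the locus where $f$ is not smooth. By Lemma $3$, we have $\dim R\le 1$. Away from $R$, the diagonal is a Cartier divisor of $Z_0$ with normal bundle $-\omega$.

\begin{lemm}
The morphism $Z\to Z_0$ is an isomorphism outside a subset of $Z$ of dimension at most $2$. The space $\NS(T)_\rp$ is spanned by the exceptional divisors, the classes $H_1,H_2,h,E$, and the classes $D_1,D_2$ for $D\in V$.
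\end{lemm}

\begin{proof}
The fibres of $f$ have embedding dimension at most $2$ at every point. Along the $C_p$ this follows from \eqref{loc}. Along the $B_j$, which are sections, $f$ is smooth. Elsewhere, the fibres lie in the smooth locus of a surface $\pp(1,1,a)$. The conormal sheaf of the diagonal is $\Omega^1_{Y/\pp^2}$, so the fibres of $Z\to Z_0$ have dimension at most $1$. Since $\dim R\le 1$, the first assertion follows. Note also that $Z_0$ is smooth outside $R\times_{\pp^2}R$, hence in codimension one.

The generic fibre of $T\to\pp^2$ is $C\times C$, where $C$ is the generic fibre of $f$. The curve $C$ has a rational point, so
$$
\Pic(C\times C)\simeq\Pic(C)\oplus\Pic(C)\oplus\End_{\cp(\pp^2)}(J).
$$
By Lemma $3$, this group is generated by the diagonal and by the pull-backs from the two factors. As $Y$ is $\qp$-factorial, \eqref{V} shows that, modulo the classes in the statement, any divisor of $T$ is a combination of prime divisors $G$ that do not dominate $\pp^2$.

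If the image of such a $G$ in $Z_0$ has dimension at most $2$, then $G$ is exceptional, by the first assertion. Otherwise this image is a component of $\pi^{-1}(\Gamma)$ for some irreducible curve $\Gamma\subset\pp^2$. But $\pi^{-1}(\Gamma)$ is irreducible, by flatness and by Lemma $3$. So the pull-back of $\Gamma$ to $T$ is a positive multiple of $G$ plus exceptional divisors, and its class is a multiple of $h$.
\end{proof}

\begin{lemm}
Let $p$ be a resolved node and let $\Sigma_p\subset Z$ be the strict transform of $C_p\times C_p$. Then $\Sigma_p$ is isomorphic to $C_p\times C_p$, it lies in the smooth locus of $Z$, and $\Sigma_p^2=2$.
\end{lemm}

\begin{proof}
We use the coordinates \eqref{loc}, with primes on the second factor. Near $C_p\times C_p$, the variety $Z_0$ has equations
$$
u\lambda_1=u'\lambda_1',\qquad v\lambda_0=v'\lambda_0'.
$$
Let $M$ be the total space of $\mathcal{O}_{\pp^1\times\pp^1}(-1,-1)^{\oplus2}$, with fibre coordinates $(m,m')$. The formulas
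$$
u=m\lambda_1',\qquad u'=m\lambda_1,\qquad v=m'\lambda_0',\qquad v'=m'\lambda_0
$$
send a neighbourhood of the zero section of $M$ to $Z_0$. This map is an isomorphism onto its image, except over the two points $\lambda_1=\lambda_1'=0$ and $\lambda_0=\lambda_0'=0$ of $\pp^1\times\pp^1$.

Near the first point, we set $\lambda_0=\lambda_0'=1$. On $Z_0$ we then have $v=v'$ and
$$
(u-u')\lambda_1+u'(\lambda_1-\lambda_1')=0,
$$
and the diagonal has ideal $(u-u',\lambda_1-\lambda_1')$. The surface $\Sigma_p$ lies in the chart of the blow-up where $u-u'=-m(\lambda_1-\lambda_1')$. In this chart we get $u'=m\lambda_1$ and $u=m\lambda_1'$, so it coincides with $M$. The second point is treated in the same way. Thus a neighbourhood of $\Sigma_p$ in $Z$ is a neighbourhood of the zero section in $M$, and
$$
\Sigma_p^2=c_2\big(\mathcal{O}(-1,-1)^{\oplus2}\big)=2. \qedhere
$$
\end{proof}

All the other intersection numbers that we need come from two rules. First, the class of $Z_0$ in $Y\times Y$ is the pull-back $h_1^2+h_1h_2+h_2^2$ of the diagonal of $\pp^2\times\pp^2$. So if $\alpha$ and $\beta$ are products of $i$ and $4-i$ divisor classes of $Y$, then
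\begin{equation}\label{rule1}
\alpha_1\beta_2=(\alpha h^{3-i})(\beta h^{i-1})\qquad (1\le i\le 3),
\end{equation}
and $\alpha_1\beta_2=0$ for $i=0,4$. Second, Lemma $4$ shows that $E$ maps birationally onto $Y$. The push-forward of $E^2$ to $Y$ is $-\omega$, since this holds outside $R$ and $\dim R\le1$. Hence, for $\alpha$ and $\beta$ of suitable degrees,
\begin{equation}\label{rule2}
E\alpha_1\beta_2=\alpha\beta,\qquad E^2\alpha_1\beta_2=-\omega\alpha\beta .
\end{equation}
In both rules, the left hand side is computed on $Z$ and the right hand side on $Y$.

\subsection{Proof of Theorem $2$}

We consider on $Z$ the classes
$$
A:=H_1+H_2,\qquad F:=E-\frac1n(H_1+H_2-h).
$$
The class $A$ is nef. We write $Q(x,y):=xyA^2$, and we denote by $V_1$ and $V_2$ the two pull-backs of $V$.

\begin{lemm}
The sum
$$
\mathcal{N}:=(\rp H_1\oplus\rp H_2\oplus\rp h)\oplus\rp F\oplus V_1\oplus V_2
$$
is direct, and its four summands are pairwise orthogonal for $Q$. We have $Q(F,F)=-4\gamma$, and $Q$ has signature $(1,\dim\mathcal{N}-1)$ on $\mathcal{N}$.
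\end{lemm}

\begin{proof}
By \eqref{Y} and \eqref{rule1}, the Gram matrix of $(H_1,H_2,h)$ is
$$
n^2\begin{pmatrix}3&4&3\\4&3&3\\3&3&2\end{pmatrix}.
$$
Its determinant is positive and $Q(H_1-H_2,H_1-H_2)<0$, so its signature is $(1,2)$. By \eqref{omega} and \eqref{rule2}, we have
$$
Q(E,H_1)=Q(E,H_2)=Q(E,h)=4n,\qquad Q(E,E)=-4(\gamma-1).
$$
It follows that $F$ is orthogonal to $H_1,H_2,h$ and that
$$
Q(F,F)=Q(E,F)=-4(\gamma-1)-4=-4\gamma.
$$

Let $D,D'\in V$. When $x$ is one of $H_1,H_2,h,E,D'_2$, each term in the expansion of $Q(D_1,x)$ by \eqref{rule1} and \eqref{rule2} either vanishes for degree reasons or has a factor $DH^2$, $DHh$ or $Dh^2$. So $Q(D_1,x)=0$ by \eqref{V}. Finally,
$$
Q(D_1,D'_1)=2n\,DD'H+n\,DD'h .
$$
The spaces $W$ and $W'$ are orthogonal for this form. It equals $-3n\langle\cdot,\cdot\rangle$ on $W$, and it takes the value $-n\sum c_j^2$ at $\sum c_jB_j\in W'$. By Lemma $1$, it is negative definite. The same holds for $V_2$ by symmetry. The whole Gram matrix is thus nondegenerate, so the sum is direct and the signature is as stated.
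\end{proof}

We can now bound the fourth powers. Let $D^{(1)},\ldots,D^{(r)}$ be an orthonormal basis of $W$, and put
$$
a_p:=\sum_{i=1}^r q_p\big(D^{(i)}\big)^2 .
$$

\begin{prop}
We have $\displaystyle\frac12\sum_p a_p^2\le r+\frac{r^2}{\gamma}$.
\end{prop}

\begin{proof}
Let
$$
\Theta:=\sum_{i=1}^r D^{(i)}_1D^{(i)}_2 .
$$
The classes of $W$ are trivial on the $B_j$, so that $D^{(i)}D^{(k)}h=D^{(i)}D^{(k)}H=-\delta_{ik}$. Rules \eqref{rule1} and \eqref{rule2} give
$$
\Theta^2=\sum_{i,k}\big(D^{(i)}D^{(k)}h\big)^2=r,\qquad \Theta AE=2\sum_i \big(D^{(i)}\big)^2H=-2r .
$$
Let $x$ be a divisor class pulled back from one of the two factors. In each term of $\Theta Ax$, at least one factor of \eqref{rule1} is a single $D^{(i)}$ multiplied by a monomial in $H$ and $h$. Hence $\Theta Ax=0$ by \eqref{V}. In particular, $\Theta AF=-2r$.

For a resolved node $p$, Lemma $5$ gives
$$
\Theta\Sigma_p=a_p,\qquad \Sigma_p^2=2 .
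$$
Moreover, $A$ is trivial on $\Sigma_p$, and the surfaces $\Sigma_p$ are pairwise disjoint. We introduce the admissible class
$$
\theta:=\Theta-\frac{r}{2\gamma}AF-\frac12\sum_{p\text{ resolved}}a_p\Sigma_p .
$$
By Lemma $6$ and the above, $\theta Ax=0$ whenever $x$ is pulled back from one of the factors, and
$$
\theta AF=-2r+\frac{r}{2\gamma}\cdot4\gamma=0 .
$$
So hypothesis (iii) of Lemma $2$ holds. Hypotheses (i) and (ii) are given by Lemmas $4$ and $6$. Since $a_p=0$ at the nodes that are not resolved, we obtain
$$
0\le\theta^2=r+\frac{2r^2}{\gamma}-\frac{r^2}{\gamma}-\sum_pa_p^2+\frac12\sum_pa_p^2=r+\frac{r^2}{\gamma}-\frac12\sum_pa_p^2 . \qedhere
$$
\end{proof}

By Lemma $1$, we have $\sum_pa_p=dr$. The Cauchy--Schwarz inequality and Proposition $1$ now give
$$
\frac{d^2r^2}{2N}\le\frac12\sum_pa_p^2\le r+\frac{r^2}{\gamma}.
$$
Dividing by $r^2$ ends the proof of Theorem $2$. $\hfill\square$

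\begin{rema}
The number $\gamma$ is the first Betti number of a general fibre of $f$ deprived of its $n$ points on the $B_j$. If equality holds in Theorem $2$, then $a_p=dr/N$ for all $p$. In that case every node is resolved, so $X$ has a projective small resolution.
\end{rema}

\section{Bounds for the defect and for the number of nodes}

We recall two classical inequalities in Subsection $3.1$. We then prove Theorem $1$ in Subsection $3.2$ and Theorem $3$ in Subsection $3.3$.

\subsection{Preliminaries}

Let $X_t$ be a smooth threefold of the same type and degree as $X$, and let $S\in|H|$ be a general surface. We put
$$
b:=h^{2,1}(X_t),\qquad c:=h^{1,1}(S)-1 .
$$
The next lemma is well known \cite{Cle}, \cite{Wer}, \cite{Cyn}. We include its short proof.

\begin{lemm}
We have $N\le b+r$ and $r\le c$.
\end{lemm}

\begin{proof}
Let $\widehat{X}$ be the blow-up of $X$ at its nodes. Nodes are rational singularities, so $\widehat{X}$ and $X_t$ have the same numbers $h^{0,i}$, which vanish for $i=1,2$. Thus $b_2(\widehat{X})=1+r+N$, while $b_2(X_t)=1$. Passing from $X_t$ to $\widehat{X}$ replaces $N$ spheres of dimension three by $N$ quadric surfaces, which increases the Euler characteristic by $4N$. It follows that $h^{2,1}(\widehat{X})=b+r-N$, whence the first inequality. By Lemma $1$, the space $W$ embeds into the primitive part of $H^{1,1}(S)$, whence the second one.
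\end{proof}

\subsection{The maximal defect. Proof of Theorem $1$}

For the upper bounds, we may suppose that $r\ge1$.

\vskip1mm
\noindent {\it Upper bound in case $(A)$.} By Griffiths' description of the Hodge numbers of a hypersurface \cite{Voi}, $b$ counts the quadruples in $\{1,\ldots,d-1\}^4$ whose sum lies strictly between $d$ and $2d$, and $c$ counts those with sum $2d$. Lemma $7$ gives
\begin{align*}
N\le b+c&=\binom{2d}{4}-4\binom{d+1}{4}-\binom{d}{4}\\
&=\frac{d(d-1)(11d^2-23d+14)}{24}<\frac{11}{24}\,d^2(d-1)^2 .
\end{align*}
By Theorem $2$,
$$
\frac1r>\frac{12}{11(d-1)^2}-\frac1{(d-1)^2}=\frac{1}{11(d-1)^2}.
$$

\vskip1mm
\noindent {\it Upper bound in case $(B)$.} By Miyaoka \cite{Miy}, a nodal surface of degree $d\ge4$ in $\pp^3$ has at most $\frac49d(d-1)^2$ nodes. So $N<\frac49d^2(d-1)$, and Theorem $2$ gives
$$
\frac1r>\frac{9}{8(d-1)}-\frac1{d-1}=\frac1{8(d-1)} .
$$

\vskip1mm
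\noindent {\it Examples in case $(A)$.} Let $X$ be the hypersurface
$$
l_1\cdots l_d=m_1\cdots m_d,
$$
where the $l_i$ and $m_j$ are general linear forms. By Bertini's theorem, it is smooth outside the planes $\Pi_{ij}=\{l_i=m_j=0\}$. At most four of the forms vanish at any point. So the singular points are the points $l_i=l_{i'}=m_j=m_{j'}=0$ with $i<i'$ and $j<j'$, and they are nodes. Thus $N=\binom d2^2$. The local class of $\sum c_{ij}\Pi_{ij}$ at such a node is
$$
\pm(c_{ij}-c_{ij'}-c_{i'j}+c_{i'j'}).
$$
These linear forms in the $c_{ij}$ span a space of dimension $(d-1)^2$, so $r\ge(d-1)^2$. Since $d^2/(2N)=2/(d-1)^2$, Theorem $2$ gives the opposite inequality.

\vskip1mm
\noindent {\it Examples in case $(B)$.} Let $X$ be the double solid
$$
w^2=g^2+l_1\cdots l_d,
$$
where $g$ is a general form of degree $d/2$ and the $l_i$ are general linear forms. In the same way, its singular points are the points $w=g=l_i=l_j=0$ with $i<j$, and they are nodes. Thus $N=\frac d2\binom d2$. The divisor $\sum c_i\{l_i=w-g=0\}$ has local classes $\pm(c_i-c_j)$, so $r\ge d-1$. Since $d^2/(2N)=2/(d-1)$, Theorem $2$ gives $r=d-1$. This completes the proof of Theorem $1$. $\hfill\square$

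\vskip2mm

Theorem $2$ is an equality for both families. It is also an equality for the four classical threefolds below. For each of them, Lemma $7$ gives $r\ge N-b$, and Theorem $2$ shows that $r$ cannot be larger.
$$
\begin{array}{l|ccccc}
 & d & \gamma & N & b & r\\ \hline
\text{Segre cubic} & 3 & 4 & 10 & 5 & 5\\
\text{Burkhardt quartic} & 4 & 9 & 45 & 30 & 15\\
\text{double solid of a Kummer quartic} & 4 & 3 & 16 & 10 & 6\\
\text{double solid of Barth's sextic} & 6 & 5 & 65 & 52 & 13
\end{array}
$$

\subsection{The number of nodes. Proof of Theorem $3$}

Inserting the inequality $N\le b+r$ into Theorem $2$, we get
\begin{equation}\label{quad}
P(r):=(b+r)(\gamma+r)-\tfrac12d^2\gamma\, r\ge0 ,
\end{equation}
and this is also true for $r=0$. The polynomial $P$ is convex. So if $r_0$ is an integer with $P(r_0+1)<0$ and $P(c)<0$, the inequality $r\le c$ forces
$$
r\le r_0\qquad\text{and}\qquad N\le b+r_0 .
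$$
Theorem $3$ is then read from the following table.
$$
\begin{array}{c|c|ccc|c|c|cc|c}
\text{type} & d & \gamma & b & c & P(r) & r_0 & P(r_0+1) & P(c) & b+r_0\\ \hline
(A) & 5 & 16 & 101 & 44 & r^2-83r+1616 & 31 & -16 & -100 & 132\\
(A) & 6 & 25 & 255 & 85 & r^2-170r+6375 & 55 & -9 & -850 & 310\\
(B) & 6 & 5 & 52 & 19 & r^2-33r+260 & 13 & -6 & -6 & 65\\
(B) & 8 & 7 & 149 & 37 & r^2-68r+1043 & 23 & -13 & -104 & 172
\end{array}
$$
$\hfill\square$

\begin{rema}
The third row gives another proof of the theorem of Jaffe and Ruberman \cite{JR} that a nodal sextic surface has at most $65$ nodes. It makes no use of binary codes.
\end{rema}

\section{Comparison with related results. Improvements}

We compare our results first with the known lower bounds for $N$, then with the known upper bounds.

\subsection{About the least number of nodes}

Theorem $2$ can be rewritten as
$$
N\ge\frac{d^2\gamma\, r}{2(\gamma+r)} .
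$$
For $r=1$ in case $(B)$, this reads $N\ge d(d-1)/2$, which is exactly Cheltsov's bound \cite{Ch1} for double solids. For $r=1$ in case $(A)$, it gives about $d^2/2$ nodes, half of the sharp bound $(d-1)^2$ of \cite{Ch2}. The strength of Theorem $2$ lies in its dependence on $r$: it gives $N\ge d^2r/4$ in the whole range $r\le\gamma$, and it is attained at $r=\gamma$.

\subsection{About the greatest number of nodes}

In case $(A)$, Varchenko's bound \cite{Var} is
$$
N\le b+c-\binom d3 ,
$$
where $c-\binom d3$ is asymptotic to $d^3/2$. Theorem $1$ and Lemma $7$ give instead
$$
N<b+11(d-1)^2 .
$$
The leading term $11d^4/24$ is the same in both bounds. For surfaces of large degree, Miyaoka's bound remains better than the one coming from \eqref{quad}.

Theorem $3$ does not determine the maximal numbers of nodes. For quintic threefolds the maximum lies between $130$ and $132$, and for octic surfaces between $168$ and $172$. The remaining cases are however very constrained. By Theorem $2$ and Lemma $7$, a quintic with $131$ or $132$ nodes would have defect exactly $N-101$, so that its blow-up at the nodes would satisfy $h^{2,1}=0$.

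\section{Conclusion}

The maximal defect of a nodal hypersurface of degree $d$ in $\pp^4$ has order $d^2$, and that of a nodal double solid has order $d$. Both facts follow from one sharp inequality, which also lowers the known bounds for the number of nodes of quintic threefolds and of octic surfaces. We do not know the best constants in Theorem $1$. By Theorem $2$, any improvement of the leading term in the upper bounds for the number of nodes would reduce them.

\end{document}
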